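# Lower tail large deviations of triangle counts in sparse random regular graphs, and the phase transition for triangle-freeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the logarithmic asymptotics of the probability that a uniformly random $d$-regular graph on $n$ vertices is triangle-free, for all $1\ll d\ll n$. The Poisson estimate $\exp(-(1+o(1))d^3/6)$ holds up to $d=c_*\sqrt n$, where $c_*\approx1.420$. At that point the rate function has a first order phase transition, and beyond it the rate is again explicit.

We also determine the rate function for triangle-freeness of the Erdős–Rényi graph $\mathbb G(n,c/\sqrt n)$ for every $c>0$. Here too there is a first order transition, at $c\approx4.341$. Explicit lower tail rates for triangle counts follow in both models. The main step is the exact solution of two variational problems over kernels.

## 1. Introduction and main results

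### 1.1. Setup and main results

Upper tails of subgraph counts in sparse random graphs have been studied intensively, most recently in the uniformly random $d$-regular graph $\mathbb G_n^d$ on $n$ vertices (with $nd$ even). Basak and Karmakar [1] determined the upper tail for regular subgraphs at essentially all sparsities. That event is produced by $o(nd)$ edges, and so few edges are almost independent.

The lower tail can involve a positive fraction of all the edges. Its basic case is the probability that the number $T$ of triangles is zero. Even in the Erdős–Rényi graph $\mathbb G(n,p)$, this problem is delicate when $p\asymp n^{-1/2}$, where Poisson behavior competes with bipartite structure. In this article we solve it in both models.

For $|\theta|\le1$ and $b>0$, set
$$I(\theta):=\tfrac12\big[(1+\theta)\log(1+\theta)+(1-\theta)\log(1-\theta)\big]=\sum_{k\ge1}\frac{\theta^{2k}}{2k(2k-1)},$$
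$$\Phi(b):=\min_{0\le\theta\le1}\Big\{I(\theta)+\frac b3(1-\theta^3)\Big\},\qquad \Psi(b):=\min_{\rho>0}\big\{1-\rho+\rho\log\rho+\rho\,\Phi(b\rho^2)\big\}.$$
In the regular model we write $p:=d/n$. In both models we write $N:=n^2p/2$.

**Theorem 1.1 (Random regular graphs).** *If $1\ll d\ll n$, then*
$$-\log\mathbb P(\mathbb G_n^d\text{ is triangle-free})=(1+o(1))\min_{0\le\theta\le1}\Big\{\frac{nd}2I(\theta)+\frac{d^3}6(1-\theta^3)\Big\}.$$

**Theorem 1.2 (Erdős–Rényi graphs).** *If $p\sqrt n\to c\in(0,\infty)$, then*
$$-\log\mathbb P(\mathbb G(n,p)\text{ is triangle-free})=(\Psi(c^2)+o(1))\,N.$$

The minimum in Theorem 1.1 equals $N\Phi(d^2/n)$. The parameter $\theta$ describes two equal classes of vertices, with edge density proportional to $1+\theta$ between the classes and to $1-\theta$ inside them. The optimal $\theta$ jumps.

**Proposition 1.3 (Phase transitions).**

(i) *The function $I(\theta)/\theta^3$ has a unique minimizer $\theta_*$ on $(0,1]$. Put $b_*:=3I(\theta_*)/\theta_*^3$. Then $\Phi(b)=b/3$ if and only if $b\le b_*$. For $b>b_*$ the optimal $\theta$ is the larger root $\theta_b$ of $\operatorname{artanh}\theta=b\theta^2$. At $b_*$ the derivative $\Phi'$ jumps from $1/3$ to $(1-\theta_*^3)/3$.*

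(ii) *Let $\rho_b$ solve $\rho=e^{-b\rho^2}$. There is $b_\dagger\in(0,\infty)$ such that $\Psi(b)=1-\rho_b-\frac23b\rho_b^3$ if and only if $b\le b_\dagger$. Moreover, $\Psi$ is not differentiable at $b_\dagger$.*

Numerically, $\theta_*\approx0.948$, $\sqrt{b_*}\approx1.420$, $\sqrt{b_\dagger}\approx4.341$ and $\rho_{b_\dagger}\approx0.265$. These decimals are not used in the proofs.

Both theorems come from a computation of the Laplace transform of $T$. We use the convention $0^0=1$.

**Theorem 1.4 (Laplace transform).** *Suppose that*
$$p\to0,\qquad s=s_n\in(0,1],\qquad snp^2\to b\in(0,\infty).\tag{1.1}$$
*Then $-N^{-1}\log\mathbb E(1-s)^T$ converges to $\Phi(b)$ in $\mathbb G_n^d$, and to $\Psi(b)$ in $\mathbb G(n,p)$.*

**Corollary 1.5 (Lower tails).** *Let $n^{-1/2}\ll p\ll1$ and $\mu:=n^3p^3/6$. Then $-N^{-1}\log\mathbb P(T\le\eta\mu)$ converges*

(i) *in $\mathbb G_n^d$, to $I((1-\eta)^{1/3})$, for $0\le\eta\le1-\theta_*^3\approx0.148$;*

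(ii) *in $\mathbb G(n,p)$, to $1-\rho+\rho\log\rho$, for $\eta=\rho^3$ with $\rho_{b_\dagger}<\rho<1$.*

To state the central result, call a symmetric nonnegative matrix $W$ indexed by a finite probability space $(\Omega,\pi)$ a *kernel*. Call it *regular* if $\int W_{xy}\,d\pi(y)=1$ for all $x$. With all integrals taken against $\pi$, define
$$t(W):=\iiint W_{xy}W_{yz}W_{zx},\qquad \mathcal E_b(W):=\iint(W\log W-W+1)+\frac b3\,t(W).$$

**Theorem 1.6 (Variational problems).** *For every $b>0$, the infimum of $\mathcal E_b$ over regular kernels is $\Phi(b)$, and its infimum over all kernels is $\Psi(b)$.*

**Remark.** We do not determine the lower tail for the values of $\eta$ omitted from Corollary 1.5, and we do not prove a theorem on the conditional structure of the graph. Some restriction in part (i) is to be expected. In a related dense problem, balanced two-block graphons fail to be optimal for small deviations [16].

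### 1.2. Background and related results

For $\mathbb G(n,p)$, the inequality of Janson, Łuczak and Ruciński [8] gives $-\log\mathbb P(T=0)\sim\mu$ when $n^{-1}\ll p\ll n^{-1/2}$. Łuczak [13] showed that bipartite graphs determine the rate when $p\gg n^{-1/2}$. For $p=c/\sqrt n$, Jenssen, Perkins, Potukuchi and Simkin [9] found the rate function for $c<e^{-1/2}\approx0.607$ and showed that it is non-analytic at some $c\le4.342$. See [10] for other subgraphs. Theorem 1.2 covers every $c$ and identifies the location and order of the transition.

For $p\gg n^{-1/2}$, Kozma and Samotij [11] reduced lower tails to a variational problem. Zhao [18] showed that, for triangles in the sparse limit, constant kernels are optimal when $\rho\ge0.466$ and not when $\rho<0.209$. Corollary 1.5(ii) lowers the first threshold to about $0.265$.

Kwan and Pham [12] recently studied lower tails at criticality in $\mathbb G(n,p)$ and $\mathbb G(n,m)$, combining graphon entropy with a Poisson cost. We claim no novelty for the reduction to a variational problem in the Erdős–Rényi model. We include a proof because the regular model needs the same argument. To our knowledge, Theorem 1.6 and the results on $\mathbb G_n^d$ are new.

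For $\mathbb G_n^d$, McKay, Wormald and Wysocka [14] obtained the asymptotics of $\mathbb P(T=0)$ itself for $d=o(n^{1/5})$. Large deviations were studied in [4] for dense regular graphs, and in [1, 2, 7] for upper tails in sparse ones.

### 1.3. Notational conventions

We write $a_n\ll b_n$ for $a_n/b_n\to0$, and $[n]=\{1,\dots,n\}$. The indicator that $uv$ is an edge is $X_{uv}$. The symbol $o_\alpha(1)$ denotes an error whose limit superior in $n$ tends to zero with $\alpha$.

A kernel acts on $L^2(\pi)$, and $W^k$ is the kernel of its $k$-th power. Thus $t(W)=\operatorname{tr}W^3$. We write $W_x$ for a row of $W$, and $\operatorname{Ent}(W):=\iint W\log W$.

Let $W^{(\theta)}$ be the kernel on two equally likely points with diagonal entries $1-\theta$ and off-diagonal entries $1+\theta$. It is regular, and
$$\mathcal E_b(\rho W^{(\theta)})=1-\rho+\rho\log\rho+\rho I(\theta)+\tfrac b3\rho^3(1-\theta^3).\tag{1.2}$$

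### 1.4. Outlines of the proofs

*Reduction to a variational problem.* We reveal the pairs of vertices in lexicographic order. In a triangle-free graph, a pair with an earlier common neighbor cannot be an edge. The other pairs must therefore have larger conditional probabilities, and the resulting entropy cost is the term $\frac b3t(W)$. Exact martingales turn this into matching bounds. The construction for the lower bound is modeled on the triangle-free process [3], and the upper bound uses relative entropy, as in [11].

*Solving the variational problem.* We vary the measure $\pi$ as well as the entries of $W$, in the spirit of Zykov symmetrization and of Motzkin and Straus [15]. The second variation shows that a minimizer has only one positive eigenvalue. For such a kernel, the odd terms in the power series of the entropy have a favorable sign, and the sharp inequality follows. In the regular case, the second variation must be combined with the bound $W\le e$, which we derive from the first variation.

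**Organization of the rest of the paper.** Section 2 collects standard estimates, and Section 3 treats $d\ll\sqrt n$. Sections 4 and 5 prove Theorem 1.4 and its consequences, assuming Theorem 1.6 and Proposition 1.3. These two results are proved in Section 6.

## 2. Enumeration and entropy estimates

**Lemma 2.1.** *Let $1\ll d\ll n$ and $p=d/n$.*

(a) *For fixed $K\ge1$, $\ \mathbb P(\mathbb G(n,Kp)\text{ is $d$-regular})=\exp((1+\log K-K+o(1))N)$.*

(b) *If $m\gg d$, the number $B_m$ of $d$-regular bipartite graphs with two given sides of size $m$ is at least $(em/d)^{md}e^{-o(md)}$.*

*Proof.* (a) By Liebenau and Wormald [19], for $1\le d\le n-2$ the number of $d$-regular graphs is asymptotic to
$$\sqrt2e^{1/4}\big(x^x(1-x)^{1-x}\big)^{\binom n2}\binom{n-1}d^n,\qquad x=\frac d{n-1}.$$
In our range this is $(en/d)^Ne^{o(N)}$. Each such graph has probability $(Kp)^Ne^{-KN+o(N)}$.

(b) By the van der Waerden and Brégman bounds [17], a $k$-regular bipartite graph with sides of size $m$ has between $(k/e)^m$ and $(k!)^{m/k}$ perfect matchings. Hence $K_{m,m}$ has at least $((m-d)/e)^{md}$ sequences of $d$ disjoint perfect matchings. A given graph is the union of at most $\prod_{k\le d}(k!)^{m/k}=(d/e^2)^{md}e^{o(md)}$ of these sequences. ∎

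Now assume (1.1). Define a measure of total mass at most one by
$$Q_r(G):=(1-s)^{T(G)}\,\mathbb P(\mathbb G(n,r)=G).$$
Order the pairs $uv$, $u<v$, lexicographically, and put $Y_{uv}:=\sum_{z<u}X_{zu}X_{zv}$. Then $Y_e$ depends only on pairs preceding $e$, and $T=\sum_eX_eY_e$.

For a law $\nu$ on graphs, let $q_e$ be the conditional probability of the edge $e$ given the preceding pairs. If $r$ and all $q_e$ are $O(p)$, the chain rule for relative entropy gives
$$D(\nu\|Q_r)=\mathbb E_\nu\sum_e\Big[q_e\log\frac{q_e}r-q_e+r-q_eY_e\log(1-s)\Big]+o(N).\tag{2.1}$$
Every summand is nonnegative. Also, by the log-sum inequality, every event $\mathcal A$ satisfies
$$\nu(\mathcal A)\log Q_r(\mathcal A)\ge-D(\nu\|Q_r)-\log2.\tag{2.2}$$

## 3. Poisson regime

**Proposition 3.1.** *If $1\ll d\ll\sqrt n$, then $-\log\mathbb P(T=0)=(1+o(1))d^3/6$ in $\mathbb G_n^d$.*

*Proof.* For $s\in[0,1)$, let $\mathbb P_s$ be the law on $d$-regular graphs proportional to $(1-s)^T$. Since
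$$-\frac d{ds}\log\mathbb E(1-s)^T=\frac{\mathbb E_sT}{1-s},$$
it suffices to prove that $\mathbb E_sT=(1+o(1))(1-s)d^3/6$ uniformly in $s$.

Given an edge $uw$, choose an oriented edge $xy$ with $\operatorname{dist}(u,x)\ge3$ and $\operatorname{dist}(w,y)\ge3$. Replace $uw,xy$ by $ux,wy$. There are $(1-o(1))nd$ choices, and none creates a triangle.

Apply this switching to the edge $uw$ of an ordered triangle $(u,v,w)$. The number of triangles decreases, and the switching is recovered from the path $(x,u,v,w,y)$ in the new graph. Therefore $(1-o(1))\,6nd\,\mathbb E_sT\le(1-s)nd^4$, which is the upper bound.

The same switching removes a specified edge $uw$, and it can then be reversed in at most $d^2$ ways. By induction on the number of edges,
$$\mathbb P_s(F\subseteq G)\le(2d/n)^{e(F)}\qquad\text{whenever }e(F)\le6.\tag{3.1}$$

For the lower bound, consider the $nd(d-1)^3$ non-backtracking walks $(x,u,v,w,y)$. Call a walk *spoiled* if one of the following holds:

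- it repeats a vertex;
- $uw$ or $xy$ is an edge;
- $u,w$ have a common neighbor other than $v$;
- $x,y$ have a common neighbor.

In each case, for some $k$, the walk has $k$ consecutive edges on a cycle of length at most $k+2$. By (3.1), the expected number of spoiled walks is $O(d^6)=o(nd^4)$.

For an unspoiled walk, replacing $ux,wy$ by $uw,xy$ creates only the triangle $uvw$. A graph $G'$ arises in this way at most $6nd\,T(G')$ times. Hence $(1-o(1))(1-s)nd^4\le6nd\,\mathbb E_sT$. ∎

## 4. Critical regime: the lower bound

In this section and the next we assume (1.1).

**Proposition 4.1.** *Let $W$ be a fixed kernel with $W\mathbf 1\equiv\rho$. There is a family $\mathcal A$ of graphs on $[n]$ with*
$$Q_p(\mathcal A)\ge\exp(-(\mathcal E_b(W)+o(1))N)$$
*whose members satisfy $\sum_u|\deg u-\rho np|=o(N)$ uniformly.*

We first show how this gives one half of Theorem 1.4.

*Proof of the lower bound on $\mathbb E(1-s)^T$.* For $\mathbb G(n,p)$, combine Proposition 4.1 with (1.2).

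For $\mathbb G_n^d$, it suffices to bound the $Q_p$-mass of the $d$-regular graphs from below. Fix a small $\alpha>0$, and then $\varepsilon>0$ small in terms of $\alpha$ and $b$. Put $m:=\lfloor\alpha n\rfloor$ and $n':=n-2m$. Let $Q'$ be the analogue of $Q_p$ on $[n']$.

Take $\theta$ optimal for $\Phi(b)$, and apply Proposition 4.1 on $[n']$ to the kernel $\frac{1-\varepsilon}{1-2\alpha}W^{(\theta)}$. We obtain a family of $Q'$-mass at least $\exp(-(\Phi(b)+o_\alpha(1))N)$ in which $\sum_u|\deg u-(1-\varepsilon)d|=o(N)$.

*Cleaning.* In each graph of this family, delete edges at vertices of degree greater than $d$ until no such vertex remains. Call a vertex *bad* if its degree is now below $(1-2\varepsilon)d$, and *good* otherwise. There are $o(n)$ bad vertices. Delete all edges between them.

In total at most $\gamma N$ edges have been deleted, for some $\gamma=o(1)$. Deletion does not increase $T$. So the cleaned family has smaller $Q'$-mass by a factor of at most
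$$\sum_{i\le\gamma N}\binom{\binom n2}{i}(2p)^i=e^{o(N)}.$$

*Completion.* Let $G'$ be a cleaned graph, and give each vertex $u$ a set of $d-\deg u$ half-edges. Their total number $2j$ is even and equals $\varepsilon n'd+o(N)$. Only $o(N)$ of them are at bad vertices. Arrange them in a fixed list of $j$ ordered pairs $(u,v)$, with $v$ always good, and with the pairs having $u$ good listed first.

Split the remaining $2m$ vertices into sets $U,V$ of size $m$, and place any $d$-regular bipartite graph between them. For each listed pair $(u,v)$ in turn, choose an edge $xy$ with $x\in U$, $y\in V$, and replace it by $ux,vy$.

At each step there are at most $4\varepsilon d^2$ paths of length two from $u$ to $U$. Indeed, the good neighbors of $u$ account for at most $2\varepsilon d^2$ of them, and so do its neighbors in $V$. Bad neighbors account for none: if $u$ is bad it has no bad neighbor, and if $u$ is good then no bad vertex has yet been processed. Likewise there are at most $4\varepsilon d^2$ such paths from $v$ to $V$, because bad vertices never receive neighbors in $V$.

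We require that $x$ is not adjacent to $u$ and has at most $32\varepsilon d^2/m$ common neighbors with $u$. We impose the same conditions on $y$ and $v$. The number of available edges $xy$ is then at least
$$md-j-2d(m/8+d)\ge md/2.$$

Each step creates at most $2\lfloor32\varepsilon d^2/m\rfloor$ triangles. Either this number is zero, or (1.1) gives $s=O(\varepsilon b/\alpha)$. In both cases $(1-s)^T$ decreases by a factor of at most $2$, for $\varepsilon$ small.

The final graph is $d$-regular and determines $G'$. It arises from at most $d^{2j}$ sequences of choices, and each sequence determines the initial bipartite graph. The completions of $G'$ therefore have $Q_p$-mass at least
$$Q'(G')\,B_m\,p^{md}\Big(\frac{mp}{4d}\Big)^j(1-p)^{2mn}\ \ge\ Q'(G')\,e^{-O(\alpha\log(1/\alpha))N},$$
by Lemma 2.1(b). Sum over $G'$ and let $\alpha\to0$. ∎

*Proof of Proposition 4.1.* Assign types $x(u)\in\Omega$ to the vertices in proportions $\pi+o(1)$. Put $w_{uv}:=pW_{x(u)x(v)}$ and $\Lambda:=b\|W\|_\infty^2+1$.

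We generate a graph row by row. Given the earlier rows, the edges $uv$ with $v>u$ are included independently, with probabilities $q_{uv}$ defined as follows. Put
$$\lambda_{uv}:=-\sum_{z<u}\log(1-sq_{zu}q_{zv}).$$
The partial products of
$$\prod_{z<u}\frac{1-sX_{zu}X_{zv}}{1-sq_{zu}q_{zv}}$$
form a martingale. Stop it when the corresponding partial sum of $\lambda_{uv}$ first exceeds $\Lambda$, and let $M_{uv}$ be its final value. Set
$$q_{uv}:=w_{uv}M_{uv}\mathbf 1\{\lambda_{uv}\le\Lambda\}.$$
Inductively, $M_e\le e^{\Lambda+1}$ and $q_e=O(p)$. Let $\nu$ be the law of the resulting graph.

Two distinct pairs involve at least three edges of any one row. Thus, in each row, a product of at most four distinct martingales has conditional drift $O(s^2p^3)$. As $s^2np^3\to0$, we have uniformly
$$\mathbb E\prod_{e\in F}M_e=1+o(1)\qquad\text{for }|F|\le4.\tag{4.1}$$

Put $\bar\lambda_{uv}:=s\sum_{z<u}w_{zu}w_{zv}\le\Lambda-1+o(1)$. We have
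$$\lambda_{uv}\le(1+o(1))\,s\sum_{z<u}w_{zu}w_{zv}M_{zu}M_{zv}.$$
By (4.1), the right side has mean $\bar\lambda_{uv}+o(1)$ and variance $o(1)$. Consequently, uniformly in $e$,
$$\mathbb P(\lambda_e>\Lambda)=o(1),\qquad\mathbb Eq_e=w_e+o(p),\qquad\mathbb E[q_e\lambda_e]\le w_e\bar\lambda_e+o(p).$$

Whenever $q_e>0$, we have $q_e=w_e(1-s)^{Y_e}e^{\lambda_e}$. So (2.1) gives
$$D(\nu\|Q_p)\le\sum_e\Big[w_e\log\frac{w_e}p-w_e+p+w_e\bar\lambda_e\Big]+o(N)=(\mathcal E_b(W)+o(1))N.$$

Finally, $\deg u-\sum_vq_{uv}$ has mean zero and variance $O(np)$. By (4.1) and $\mathbb P(\lambda_e>\Lambda)=o(1)$, we also have $\mathbb E|\sum_v(q_{uv}-w_{uv})|=o(np)$. The degree condition therefore holds with $\nu$-probability $1-o(1)$. Apply (2.2). ∎

## 5. Critical regime: the upper bound

### 5.1. Graphs with a bound on the maximum degree

**Proposition 5.1.** *Fix $K,L\ge1$, and let $\mathcal B$ be the set of graphs with maximum degree at most $Lnp$. Then*
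$$\liminf_{n\to\infty}-\frac1N\log Q_{Kp}(\mathcal B)\ \ge\ \inf_{W:\,W\mathbf 1\le L}\Big\{\mathcal E_b(W)+K-1-\log K\iint W\Big\}.$$

*Proof of the upper bound on $\mathbb E(1-s)^T$, given Proposition 5.1.* For $\mathbb G(n,p)$, take $K=1$ and $L=2$. Harris's inequality gives $\mathbb E(1-s)^T\le Q_p(\mathcal B)/\mathbb P(\mathcal B)$, and $\mathbb P(\mathcal B)\to1$. Now apply Theorem 1.6.

For $\mathbb G_n^d$, take $L=1$ and $K$ large. Lemma 2.1(a) yields
$$\liminf_{n\to\infty}-\frac1N\log\mathbb E(1-s)^T\ge\inf_{W\mathbf 1\le1}\Big\{\mathcal E_b(W)+\Big(1-\iint W\Big)\log K\Big\}.$$
Put $\alpha:=(\log2/\log K)^{1/2}$. Since $\mathcal E_b\ge0$ and $\Phi(b)\le\log2$, we need only consider kernels with $\iint W\ge1-\alpha^2$.

For such a kernel, let $h:=1-(1-\alpha)W\mathbf 1$. Then $\alpha\le h\le1$, $\ \int h\le2\alpha$ and $\int h^2\le4\alpha^2$. The kernel
$$W':=(1-\alpha)W+\frac{h\otimes h}{\int h}$$
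is regular. Its rank one term has norm at most $4\alpha$, and $W$ has operator norm at most $1$. Hence $t(W')\le t(W)+O(\alpha)$. By convexity,
$$\operatorname{Ent}(W')\le(1-\alpha)\operatorname{Ent}(W)+2\alpha\log(1/\alpha^2).$$
Theorem 1.6 now gives $\mathcal E_b(W)\ge\Phi(b)-O(\alpha\log(1/\alpha))$. Let $K\to\infty$. ∎

*Proof of Proposition 5.1.* Let $r:=Kp$, and let $\nu$ be the normalized restriction of $Q_r$ to $\mathcal B$. Then $-\log Q_r(\mathcal B)=D(\nu\|Q_r)$. The density of $\nu$ with respect to $\mathbb G(n,r)$ is decreasing in the edge set, so $q_e\le r$ for all $e$.

For $u<v$, define
$$\lambda_{uv}:=-\sum_{z<u}X_{zu}\log(1-sq_{zv}),\qquad M_{uv}:=\prod_{z<u}\Big(\frac{1-sX_{zv}}{1-sq_{zv}}\Big)^{X_{zu}}=(1-s)^{Y_{uv}}e^{\lambda_{uv}}.$$
The pair $zu$ precedes $zv$, so $M_{uv}$ is the final value of a martingale with mean one. The degree bound and (1.1) show that this martingale is bounded by a constant.

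For $S,S'\subseteq[n]$, consider the sums
$$\sum(X_{uv}-q_{uv})\qquad\text{and}\qquad p\sum(M_{uv}-1),\tag{5.1}$$
both taken over $u\in S$, $v\in S'$ with $u<v$. These are martingales whose increment at the pair $e$ is $O(|X_e-q_e|)$. For the second sum, revealing $e=zv$ affects at most $Lnp$ terms, each by $O(s|X_e-q_e|)$, and $snp^2=O(1)$. Both have total conditional variance $O(N)$.

Freedman's inequality [5] says that a martingale with increments at most $C$ and total conditional variance at most $V$ deviates by $x$ with probability at most $2\exp(-x^2/(2V+2Cx))$. There are $4^n$ pairs $(S,S')$, and $N\gg n$. So, with probability $1-o(1)$, all the sums (5.1) are $o(N)$. Fix an outcome with this property.

View $q/p$ as a symmetric matrix with zero diagonal and entries in $[0,K]$. Fix $\varepsilon>0$. By the weak regularity lemma [6], there is a partition of $[n]$ into boundedly many almost equal parts whose block averages approximate $q/p$ within $\varepsilon$ in normalized cut norm. Let $W$ be the kernel of block averages, and let $w_e$ be $p$ times the value of $W$ on the block containing $e$. The bound on the first sum in (5.1) gives $W\mathbf 1\le L+o(1)$.

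Using $x\log(x/y)\ge x-y$ with $x=q_e$ and $y=w_eM_e$, we get
$$q_e\log q_e-q_eY_e\log(1-s)\ \ge\ q_e\log w_e+q_e\lambda_e+q_e-w_eM_e.$$
If $w_eM_e=0$, then $q_e=0$ and this is trivial. The bound on the second sum in (5.1) gives $\sum_e(q_e-w_eM_e)\ge-o(N)$.

Next,
$$\sum_eq_e\lambda_e\ \ge\ s\sum_v\sum_{z<u<v}X_{zu}q_{zv}q_{uv}\ =\ s\sum_{z<u<v}q_{zu}q_{zv}q_{uv}+o(N).$$
For the equality, fix $v$ and write the weights $q_{zv},q_{uv}\in[0,r]$ as integrals of indicators of level sets. The first sum in (5.1) bounds the error by $r^2o(N)$, and $snr^2=O(1)$.

Finally, replacing the three factors $q$ by $w$, one at a time, shows that the last triple sum, including the factor $s$, is $(\frac b3t(W)+O(\varepsilon)+o(1))N$.

Thus, with probability $1-o(1)$, the sum in (2.1) is at least
$$N\Big[\iint\Big(W\log\frac WK-W+K\Big)+\frac b3t(W)-O(\varepsilon)-o(1)\Big].$$
It is always nonnegative. Since $W\le K$, multiplying $W$ by $1-o(1)$ enforces $W\mathbf 1\le L$ at a cost of $o(1)$. Take expectations and let $\varepsilon\to0$. ∎

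### 5.2. Proofs of Theorems 1.1 and 1.2 and Corollary 1.5

Theorem 1.2 is the case $s=1$ of Theorem 1.4.

*Proof of Theorem 1.1.* By passing to subsequences, we may assume that $d^2/n$ has a limit in $[0,\infty]$. If the limit is $0$, use Propositions 3.1 and 1.3(i). If it is finite and positive, use Theorem 1.4 with $s=1$.

Suppose that the limit is infinite. As $\Phi(b)\to\log2$ when $b\to\infty$, we must show that $\mathbb P(T=0)=2^{-N}e^{o(N)}$. For the upper bound, use $\mathbb P(T=0)\le\mathbb E(1-s)^T$ with $s=bn/d^2$, and let $b\to\infty$.

For even $n$, counting bipartite graphs with Lemma 2.1 gives
$$\mathbb P(T=0)\ge B_{n/2}\,p^Ne^{-N-o(N)}\ge2^{-N}e^{-o(N)}.$$
For odd $n$, the degree $d$ is even. Use as one component the Cayley graph of $\mathbb Z_{3d+1}$ generated by $\{d+1,\dots,2d\}$, which is $d$-regular and triangle-free. Put a bipartite graph on the other vertices. The extra cost is $p^{O(d^2)}=e^{-o(N)}$. ∎

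*Proof of Corollary 1.5.* The case $\eta=0$ is Theorem 1.1. Take $s=1-\exp(-b/(np^2))$, so that $(1-s)^T=\exp(-\frac b3NT/\mu)$. Let $\Lambda$ denote $\Phi$ or $\Psi$, according to the model. By Theorem 1.4 and Markov's inequality,
$$\mathbb P(T\le\eta\mu)\le\exp\big(-(\Lambda(b)-b\eta/3-o(1))N\big).$$
If $\Lambda$ is differentiable at $b$, then $T/\mu\to3\Lambda'(b)$ in probability under the law tilted by $(1-s)^T$. Undoing the tilt gives
$$\mathbb P(T\le\eta\mu)\ge\exp\big(-(\Lambda(b)-b\Lambda'(b)+o(1))N\big)\qquad\text{whenever }3\Lambda'(b)<\eta.$$
By Proposition 1.3, $3\Phi'(b)=1-\theta_b^3$ for $b>b_*$, and $3\Psi'(b)=\rho_b^3$ for $b<b_\dagger$. Letting $3\Lambda'(b)$ increase to $\eta$ makes the two bounds agree, with the stated values. ∎

## 6. Solution of the variational problems

Theorem 1.6 follows from two propositions. Eigenvalues are counted with multiplicity.

**Proposition 6.1.** *Let $W$ be a kernel with positive entries, with $\iint W=1$, and with exactly one positive eigenvalue. Then there is $\theta\in[0,1]$ such that*
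$$\operatorname{Ent}(W)\ge I(\theta)\qquad\text{and}\qquad t(W)\ge1-\theta^3.$$

**Proposition 6.2.** *Fix $k\ge2$. Minimize $\mathcal E_b$ over $\pi$ and $W$, either (a) among all kernels on at most $k$ points, or (b) among regular kernels on at most $k$ points. In each case there is a minimizer with positive entries and exactly one positive eigenvalue.*

*Proof of Theorem 1.6.* The upper bounds follow from (1.2). For the lower bounds, write a minimizer from Proposition 6.2 as $\rho W$ with $\iint W=1$. By Proposition 6.1 and (1.2), there is $\theta$ with $\mathcal E_b(\rho W)\ge\mathcal E_b(\rho W^{(\theta)})$. In the regular case $\rho=1$. Since $k$ is arbitrary, the theorem follows. ∎

### 6.1. An auxiliary function

For $\kappa\ge0$, define
$$R(\kappa):=\min_{0\le\theta\le1}\{I(\theta)+\kappa(1-\theta^2)\}.$$
Since $I$ is strictly convex as a function of $\theta^2$, the minimizer is unique, and $R'(\kappa)=1-\theta^2$. The minimizer is $0$ for $\kappa\le1/2$. Otherwise it is the positive root of $\operatorname{artanh}\theta=2\kappa\theta$.

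**Lemma 6.3.** *For each $\kappa>0$, the functions $m\mapsto m\log m+2mR(\kappa m)$ and $z\mapsto-\log z+R(\kappa/z)$ are convex on $(0,\infty)$.*

*Proof.* Let $\omega(\kappa):=\kappa/2+\kappa^2R'(\kappa)$. Both functions are continuously differentiable. The first has piecewise second derivative $2\omega'(\kappa m)/m$. The second has derivative $-\omega(\kappa/z)/\kappa-1/(2z)$. So it suffices to show that $\omega$ is increasing.

This is clear on $[0,1/2]$. For $\kappa>1/2$, write the minimizer as $\theta=\tanh x$. Then $2\kappa=x\coth x$ is increasing in $x$, and
$$4\omega=x\coth x+\frac{x^2}{\sinh^2x},\qquad4\frac{d\omega}{dx}=\frac{\cosh x}{\sinh^3x}\big(\sinh^2x+x\tanh x-2x^2\big).$$
The function $\sinh x\,\cosh^{-1/3}x$ has derivative $\frac23\cosh^{2/3}x+\frac13\cosh^{-4/3}x\ge1$. Hence $\sinh^3x\ge x^3\cosh x$. By the AM–GM inequality, $\sinh^2x+x\tanh x\ge2x^2$. ∎

### 6.2. Kernels with one positive eigenvalue

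*Proof of Proposition 6.1.* Let $g:=W\mathbf 1$. Since $\langle\mathbf 1,W\mathbf 1\rangle=1$ and $W$ has only one positive eigenvalue, we have $\langle f,Wf\rangle\le\langle f,g\rangle^2$ for all $f$. Therefore
$$\Xi_{xy}:=1-\frac{W_{xy}}{g_xg_y}$$
is positive semidefinite. Its diagonal entries are at most $1$, so $|\Xi_{xy}|\le1$ for all $x,y$.

*The entropy.* Let $\widehat{\mathbb E}$ denote expectation over independent $x,y$ with law $g\,d\pi$, and put $Z:=g_xg_y$. Then $\widehat{\mathbb E}[1/Z]=1$, and every row of $\Xi$ has mean zero under this law. Hence
$$\operatorname{Ent}(W)=\widehat{\mathbb E}\big[\log Z+(1-\Xi)\log(1-\Xi)\big]=\widehat{\mathbb E}\log Z+\sum_{j\ge2}\frac{\widehat{\mathbb E}[\Xi_{xy}^j]}{j(j-1)}.$$
Entrywise powers of $\Xi$ are positive semidefinite, so the odd terms are nonnegative. The even terms sum to $\widehat{\mathbb E}I(\Xi_{xy})$.

Now put
$$q:=\widehat{\mathbb E}[Z(1-\Xi_{xy}^2)]=2\langle g,Wg\rangle-\operatorname{tr}W^2\ge0.$$
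For every $\kappa>0$, Lemma 6.3 and Jensen's inequality applied to $1/Z$ give
$$\operatorname{Ent}(W)+\kappa q\ \ge\ \widehat{\mathbb E}[\log Z+R(\kappa Z)]\ \ge\ R(\kappa).$$
Optimizing over $\kappa$ yields $\operatorname{Ent}(W)\ge I(\theta)$ with $\theta:=\sqrt{(1-q)_+}$.

*The triangle density.* It remains to prove that
$$t(W)\ge\Gamma(q):=1-(1-q)_+^{3/2}.$$
Write the eigenvalues of $W$ as $\lambda>0$ and $-\lambda x_i\le0$. Since $\operatorname{tr}W\ge0$, we have $\sum x_i\le1$. Put
$$\vartheta^2:=\sum x_i^2,\qquad S:=1-\sum x_i^3,\qquad\chi:=\max_ix_i(1-x_i),$$
with $\chi=0$ if there is no $x_i$. Then $t(W)=\lambda^3S$, and
$$S\ge1-\vartheta^3\ge\tfrac32\vartheta(1-\vartheta^2),\qquad S\ge3\chi.\tag{6.1}$$
The last bound holds because $\sum_jx_j^3\le x_i^3+(1-x_i)^3$ for each $i$.

Let $c_i$ be the squared coordinate of $\mathbf 1$ along the eigenvector for $-\lambda x_i$. The identity $\langle\mathbf 1,W\mathbf 1\rangle=1$ reads $\lambda\sum c_i(1+x_i)=\lambda-1$. In particular $\lambda\ge1$. Also,
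$$\langle g,Wg\rangle=\lambda^3\Big(1-\sum c_i(1+x_i^3)\Big)=\lambda^2+\lambda^3\sum c_i(1+x_i)x_i(1-x_i)\le\lambda^2+\lambda^2(\lambda-1)\chi.$$
Consequently $q\le\lambda^2(1-\vartheta^2)+2\lambda^2(\lambda-1)\chi$.

The function $\Gamma$ is concave and nondecreasing. Using its tangent at $1-\vartheta^2$ and then (6.1), we get
$$\begin{aligned}\Gamma(q)&\le1-\vartheta^3+\tfrac32\vartheta\big[(\lambda^2-1)(1-\vartheta^2)+2\lambda^2(\lambda-1)\chi\big]\\&\le S\big[1+(\lambda^2-1)+\lambda^2(\lambda-1)\big]=t(W).\qquad∎\end{aligned}$$

### 6.3. Minimizers without a degree constraint

*Proof of Proposition 6.2(a).* Replacing $W$ by $\min\{W,1\}$ does not increase $\mathcal E_b$, so a minimizer exists by compactness. Discard the points of zero mass. All entries are positive, because $w\log w$ has derivative $-\infty$ at zero. Varying the entries gives
$$\log W_{xy}+b(W^2)_{xy}=0.$$
Now keep $W$ fixed and replace $\pi$ by $(1+\varepsilon\sigma)\pi$, where $\int\sigma=0$. The coefficient of $\varepsilon^2$ in $\mathcal E_b$ is
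$$\iint\big[W_{xy}\log W_{xy}-W_{xy}+1+bW_{xy}(W^2)_{xy}\big]\sigma_x\sigma_y=-\langle\sigma,W\sigma\rangle.$$
It must be nonnegative. So $W$ is negative semidefinite on a hyperplane, and it has exactly one positive eigenvalue. ∎

### 6.4. Regular minimizers

*Proof of Proposition 6.2(b).* Regular kernels correspond to symmetric probability matrices $P_{xy}=\pi_x\pi_yW_{xy}$, where $\pi$ is the marginal of $P$. In these coordinates,
$$\mathcal E_b=\sum_{x,y}P_{xy}\log P_{xy}-2\sum_x\pi_x\log\pi_x+\frac b3\sum_{x,y,z}\frac{P_{xy}P_{yz}P_{zx}}{\pi_x\pi_y\pi_z},\tag{6.2}$$
where terms involving a point of zero mass are omitted. This function is lower semicontinuous on a compact simplex, so it has a minimizer.

Discard the points of zero mass. Then $W>0$, since otherwise $(1-\varepsilon)W+\varepsilon$ would be better for small $\varepsilon$.

**Step 1: the first variation.** Put
$$E:=\operatorname{Ent}(W),\qquad\ell:=bW^2,\qquad a_x:=\tfrac b2(W^3)_{xx},\qquad\bar a:=\int a=\tfrac b2t(W).$$
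For a probability density $f$, write $D(f):=\int f\log f$, and let $D_x:=D(W_x)$.

Differentiating (6.2) shows that $\log W_{xy}+\ell_{xy}-a_x-a_y$ is constant. Averaging against $P$ identifies the constant as $E$. Thus
$$\log W_{xy}=E+a_x+a_y-\ell_{xy}.\tag{6.3}$$
Averaging (6.3) over $y$ with density $W_x$ gives
$$D_x=E+(Wa)_x-a_x.\tag{6.4}$$

**Step 2: the bound $W\le e$.** Let $f,g$ be positive probability densities. Put $m:=(f+g)/2$ and $\sigma:=(f-g)/(f+g)$. Pointwise,
$$f\log f+g\log g+bfg=2m\log m+2mI(\sigma)+bm^2(1-\sigma^2)\ge2m\log m+2mR(bm/2).$$
By Lemma 6.3 and Jensen's inequality,
$$D(f)+D(g)+b\langle f,g\rangle\ge2R(b/2)+D(m).\tag{6.5}$$

Set $L:=3E+2\bar a-2R(b/2)=3\mathcal E_b(W)-2R(b/2)$. Let $\theta$ be the minimizer defining $R(b/2)$, so that $b\theta=\operatorname{artanh}\theta$. Comparing $W$ with $W^{(\theta)}$ gives
$$L\le I(\theta)+b\theta^2(1-\theta)\le I(\theta)+(1-\theta)\operatorname{artanh}\theta=\log(1+\theta)\le\log2.\tag{6.6}$$

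Put $\xi:=a-\bar a$ and $\Delta:=\max\xi$. We use the Gibbs inequality $\langle\phi,f\rangle-D(f)\le\log\int e^\phi$. Substitute (6.4) for $a_x$ and $a_y$ in (6.3), and apply (6.5) to the rows $W_x,W_y$. This gives
$$\log W_{xy}\le L+2\langle\xi,m\rangle-D(m)\le L+\log\int e^{2\xi}.\tag{6.7}$$
If $\xi\equiv0$, this proves the bound. Assume therefore that $\Delta>0$. From (6.4) we also have
$$\Delta\le E+\log\int e^{\xi}.\tag{6.8}$$

Next we bound the variance of $\xi$. Apply (6.5) to $W_x,W_y$, drop the term $D(m)\ge0$, and average over $y$ with density $W_x$. The result is $D_x+(WD)_x+2a_x\ge2R(b/2)$. By (6.4), this says that
$$\xi+W^2\xi\ge-\delta,\qquad\text{where }\delta:=L-E.$$
Multiply by $\Delta-\xi\ge0$ and integrate. Since $W^2$ is positive semidefinite, we obtain $\int\xi^2\le\delta\Delta$. In particular $\delta>0$. By (6.6), both $E$ and $\delta$ are at most $\log2$.

Let $r:=\delta+\Delta$. The variable $\xi$ has mean zero, is at most $\Delta$, and has variance at most $\delta\Delta$. For such a variable, the lemmas of Bennett and Hoeffding [20] give, for all $y\ge0$,
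$$\int e^{y\xi}\le\frac\Delta re^{-y\delta}+\frac\delta re^{y\Delta}\le e^{y^2r^2/8}.\tag{6.9}$$
Combining (6.8) with the two bounds in (6.9) at $y=1$ yields
$$\frac12\le e^{-E}\le e^{-r}+\frac{\log2}r,\qquad r-\frac{r^2}8\le L\le\log2.$$
The first inequality forces $r<7$. On $[0.77,7]$ we have $r-r^2/8>0.695>\log2$, so the second forces $r<0.77$. By (6.7) and (6.9),
$$\log W_{xy}\le\log2+r^2/2<0.694+0.297<1.$$

**Step 3: the second variation.** Suppose that $Wu=\lambda u$ with $\lambda>0$, $\int u=0$ and $\int u^2=1$. Since $W>0$, we have $\lambda<1$. Define
$$A_0:=2\int au^2,\qquad A_1:=\iint W_{xy}\ell_{xy}u_xu_y,\qquad A_2:=\iint W_{xy}\log W_{xy}\,u_xu_y.$$

Replace $P_{xy}$ by $P_{xy}(1+\varepsilon(u_x+u_y))$. The marginal becomes $\pi_x(1+\varepsilon(1+\lambda)u_x)$. The coefficient of $\varepsilon^2$ in the first two sums of (6.2) is
$$(1+\lambda)-(1+\lambda)^2=-\lambda(1+\lambda).$$
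Each term of the third sum is multiplied by a factor whose $\varepsilon^2$ coefficient is
$$\lambda^2(u_x^2+u_y^2+u_z^2)-\lambda(2-\lambda)(u_xu_y+u_yu_z+u_zu_x).$$
The total coefficient is $-\lambda(1+\lambda)+\lambda^2A_0-\lambda(2-\lambda)A_1$. By minimality,
$$\lambda A_0-(2-\lambda)A_1\ge1+\lambda.\tag{6.10}$$

We also have
$$A_0+2A_1=\frac b3\iiint W_{xy}W_{yz}W_{zx}(u_x+u_y+u_z)^2\ge0.$$
Together with (6.10), this gives $A_0\ge2(1+\lambda)/(2+\lambda)>1$.

By (6.3), $A_1=\lambda(E+A_0)-A_2\ge\lambda A_0-A_2$. Substituting this into (6.10) gives
$$(2-\lambda)A_2\ge1+\lambda+\lambda(1-\lambda)A_0\ge1+\lambda(2-\lambda).$$
Hence $A_2-\lambda>1/2$.

On the other hand, $|w\log w-w+\frac12|\le\frac12$ for $0\le w\le e$. By Step 2 and $\int u=0$,
$$A_2-\lambda=\iint\Big(W_{xy}\log W_{xy}-W_{xy}+\frac12\Big)u_xu_y\le\frac12\Big(\int|u|\Big)^2\le\frac12.$$
This is a contradiction. So the eigenvalue $1$, with eigenvector $\mathbf 1$, is the only positive eigenvalue of $W$. ∎

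### 6.5. Proof of Proposition 1.3

(i) The derivative of $I(\theta)+\frac b3(1-\theta^3)$ is $\theta^2(h(\theta)-b)$, where
$$h(\theta):=\frac{\operatorname{artanh}\theta}{\theta^2}=\frac1\theta+\frac\theta3+\frac{\theta^3}5+\cdots.$$
The function $h$ is strictly convex and tends to infinity at both ends of $(0,1)$. So the only possible minimizers are $0$ and the larger root $\theta_b$ of $h=b$. This root increases continuously to $1$.

The point $0$ is a minimizer exactly when $b\le3\min_\theta I(\theta)/\theta^3=b_*$. Any minimizer of $I(\theta)/\theta^3$ is a nonzero minimizer for $\Phi(b_*)$, and hence equals $\theta_{b_*}$. For $b>b_*$ the minimizer $\theta_b$ is unique, so $\Phi'(b)=(1-\theta_b^3)/3$.

(ii) Let $(\rho,\theta)$ minimize (1.2), and put $\tau:=\rho^3(1-\theta^3)$. Stationarity in $\rho$ gives $\log\rho+I(\theta)+b\tau/\rho=0$. Therefore
$$\rho\le1,\qquad\Psi(b)=1-\rho-\tfrac23b\tau.\tag{6.11}$$
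By (i), the formula in (ii) holds exactly when some minimizer has $b\rho^2\le b_*$. With $z:=\rho\sqrt b$,
$$\sqrt b\,(\Psi(b)-1)=\min_{z>0}\big\{z\log z-z+z\Phi(z^2)-z\log\sqrt b\big\}.$$
So the minimizing values of $z$ are nondecreasing in $b$.

The formula holds for $b\le b_*$, since $\rho\le1$. It fails for large $b$, since $\Psi\le1/2$ while $1-\rho_b-\frac23b\rho_b^3\to1$. By monotonicity and continuity, it holds exactly on an interval $(0,b_\dagger]$.

Letting $b\downarrow b_\dagger$ produces a minimizer at $b_\dagger$ with $\theta\ge\theta_*$, in addition to $(\rho_{b_\dagger},0)$. If $\Psi$ were differentiable at $b_\dagger$, both minimizers would have $\tau=3\Psi'(b_\dagger)$. By (6.11) they would have the same $\rho$, and hence the same $\theta$. This is a contradiction. ∎
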